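\documentclass{article}

\usepackage[a4paper]{geometry}
\usepackage{lmodern,microtype}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[capitalise,noabbrev]{cleveref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\renewcommand{\i}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\BY}{\mathrm{BY}}
\newcommand{\SG}{\mathrm{SG}}

\title{\Large\bf On the low-lying spectrum of the antiferromagnetic XYZ chain. Completeness of the kinks and the sine-Gordon limit}
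\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The low-lying spectrum of the spin-$1/2$ XYZ chain with couplings $J_1>J_2>J_3>0$ is determined for twisted boundary conditions, and for periodic boundary conditions with an odd number of sites. It is proved that, below any fixed excitation energy, the levels and their multiplicities are those of kinks with two internal states whose rapidities solve the Bethe--Yang equations of an elliptic $S$-matrix. The error is exponentially small in the length of the chain, and no assumption about Bethe roots is made. Apart from certain resonant cases, the estimate is uniform up to the critical line. As a consequence, the low-lying levels have a massive scaling limit in large finite volume, which is governed by the $S$-matrix of the repulsive sine-Gordon model. The proofs rest on a positivity property of the fused transfer matrix and on an exact reduction of the eigenvalue problem for $L$ spins to a problem for $N$ kinks.
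\end{abstract}

\section{Introduction}

In this article, we determine all low-lying levels of the antiferromagnetic XYZ spin chain. For a closed chain of $L$ sites, its Hamiltonian is
\begin{equation}
\label{eqn:H}
H=\sum_{j=1}^L\Big(\sum_{a=1}^3J_a\sigma^a_j\sigma^a_{j+1}-e\Big),\qquad \sigma^a_{L+1}=\sigma_1^\beta\sigma_1^a\sigma_1^\beta,
\end{equation}
where $J_1>J_2>J_3>0$. Here, $\sigma^1,\sigma^2,\sigma^3$ are the Pauli matrices, $\sigma^0=1$, and $e$ is a constant that we fix below. The boundary conditions are periodic for $\beta=0$ and twisted for $\beta=1,2,3$.

On the line $J_1J_2=J_3(J_1+J_2)$, the chain is supersymmetric. Hagendorf and Li\'enardy used this property to compute the largest eigenvalue of the associated eight-vertex transfer matrix, both for closed chains of odd length \cite{HL1} and for open chains \cite{HL2}. Their method isolates one eigenvalue on one line. For the rest of the low-lying spectrum, there is a classical physical picture \cite{JKM,Luther,FT,ZZ}. All excitations should consist of kinks with two internal states. The kinks should scatter with a factorised $S$-matrix, and near the critical line $J_1=J_2$ they should become the solitons of the sine-Gordon model. Our aim is to prove this picture for the finite chain, including the assertion that there are no other states.

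\paragraph{Kinks.} Let $\ell>0$, $\nu>1$ and $\eta=\i\pi/2$. For $a=0,1,2,3$, we denote by $s_a(x)$ the multiple of the Jacobi theta function $\vartheta_{a+1}(\pi x/\ell,e^{-\pi^2\nu/\ell})$ \cite{WW} with $s_0'(0)=s_1(0)=s_2(0)=s_3(0)=1$. The $R$-matrix of the eight-vertex model is
\begin{equation}
\label{eqn:R}
R(x)=\frac{\cL(x)}{\kappa(x)},\qquad \cL(x)=\sum_{a=0}^3\frac{s_a(x)}{s_a(\eta)}\,\sigma^a\otimes\sigma^a .
\end{equation}
Its normalisation is the meromorphic continuation from the real axis of
\begin{equation}
\label{eqn:kappa}
\kappa=\exp(\rho*\ln d),\qquad \rho(x)=\frac1{2\pi\cosh x},\qquad d(x)=\frac{4s_0(x+\i\pi)s_0(x-\i\pi)}{|s_0(\i\pi)|^2},
\end{equation}
where $*$ is the convolution on $\mathbb R$. We take $\nu>2$ and set
\begin{equation}
J_a=\frac{\i\, s_a(\i\pi)}{2s_0(\i\pi)},\qquad e=\frac{\i\kappa'(\eta)}{\kappa(\eta)}-\frac \i4\sum_{a=0}^3\frac{s_a'(\eta)}{s_a(\eta)}.
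\end{equation}
Then $J_1:J_2:J_3=1:\mathrm{dn}(2K/\nu):\mathrm{cn}(2K/\nu)$, for the modulus with $K'/K=\ell/(\pi\nu)$. Up to a factor, this covers all couplings $J_1>J_2>J_3>0$. The supersymmetric line is $\nu=3$, and the critical line is $\ell=\infty$.

The energy and momentum of a kink with rapidity $\theta$, and its mass, are
\begin{equation}
\varepsilon(\theta)=\sum_{n\in\mathbb Z}\frac1{\cosh(\theta+\ell/2+n\ell)},\qquad p(\theta)=\int_0^\theta\varepsilon(x)\,\diff x,\qquad m=\varepsilon(0).
\end{equation}
Throughout, a tilde indicates that $\nu$ is replaced by $\nu-1$. The $S$-matrix is $S(\theta)=-\i\tilde R(\eta-\theta)$. The number $N\geqslant0$ of kinks is restricted by
\begin{equation}
\label{eqn:Parity}
N\equiv L\bmod 2\quad\text{for }\beta=0,1,\qquad N\equiv L+1\bmod 2\quad\text{for }\beta=2,3.
\end{equation}
For $-\ell/2\leqslant\theta_1<\dots<\theta_N<\ell/2$, we write $S_{j,k}=S_{j,k}(\theta_j-\theta_k)$ and consider the \textit{Bethe--Yang equations}
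\begin{equation}
\label{eqn:BY}
e^{\i Lp(\theta_j)}\,S_{j,j+1}\cdots S_{j,N}\,\Omega_j\,S_{j,1}\cdots S_{j,j-1}|\Psi\rangle=|\Psi\rangle,\qquad j=1,\dots,N,
\end{equation}
for $|\Psi\rangle\in(\mathbb C^2)^{\otimes N}$. Here, $\Omega_j=\sigma_j^\beta$ for $\beta\neq0$, and $\Omega_j=\i\sigma^1_1\cdots\sigma^1_N$ for $\beta=0$. We call $\theta=(\theta_1,\dots,\theta_N)$ a \textit{solution of multiplicity $D$} if these vectors form a space of dimension $D>0$. For $N=0$, there is one solution, of multiplicity one.

Let $E_1^\BY\leqslant E_2^\BY\leqslant\cdots$ be the list of the numbers $\sum_j\varepsilon(\theta_j)$ for all solutions and all $N$, each repeated $2D$ times. The factor two accounts for the two N\'eel vacua. Let $E_1\leqslant E_2\leqslant\cdots$ be the eigenvalues of $H$, repeated according to their multiplicities.

\begin{theorem}
\label{thm:Main1}
Let $\ell>0$, $\nu>2$ and $E>0$. There is a constant $c>0$ such that, for all sufficiently large $L$ (odd if $\beta=0$),
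\begin{equation}
|E_k-E_k^\BY|\leqslant e^{-cL}\qquad\text{whenever}\quad\min(E_k,E_k^\BY)\leqslant E.
\end{equation}
\end{theorem}

The theorem applies in particular to the supersymmetric chain of odd length studied in \cite{HL1}. A rotation of every second spin maps it to the case $\nu=3$, $\beta=3$.

\paragraph{The sine-Gordon limit.} For $\ell\to\infty$, we have $m\to0$, $\varepsilon(\theta)/m\to\cosh\theta$ and $p(\theta)/m\to\sinh\theta$. Let $\xi=\nu-1$. A Fourier transformation in \eqref{eqn:kappa} shows that $S$ tends to $\i\,(1\otimes\sigma^3)\,S^\SG\,(\sigma^3\otimes1)$, where $S^\SG$ is the six-vertex matrix with the weights
\begin{equation}
S_0,\qquad \frac{\sinh(\theta/\xi)}{\sinh((\i\pi-\theta)/\xi)}\,S_0,\qquad \frac{\sinh(\i\pi/\xi)}{\sinh((\i\pi-\theta)/\xi)}\,S_0,
\end{equation}
and
\begin{equation}
S_0=-\exp\left(\i\int_0^\infty\frac{\sin(k\theta)\sinh(\pi(\xi-1)k/2)}{k\sinh(\pi\xi k/2)\cosh(\pi k/2)}\,\diff k\right).
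\end{equation}
This is the Zamolodchikovs' $S$-matrix \cite{ZZ} of the sine-Gordon model at the coupling $\beta_\SG^2=8\pi(1-1/\nu)$, which ranges over the repulsive regime $(4\pi,8\pi)$. We define the levels $\mathcal E_1^\SG(r)\leqslant\mathcal E_2^\SG(r)\leqslant\cdots$ as above, with the limiting $S$-matrix, arbitrary real rapidities, $r\sinh\theta_j$ in place of $Lp(\theta_j)$, and the energies $\sum_j\cosh\theta_j$.

We call $\nu$, $\beta$ and the parity of $L$ \textit{non-resonant} if
\begin{equation}
\label{eqn:NonRes}
s_\beta(\i\pi(k+L/2))\neq0\qquad\text{for all }k\in\mathbb Z .
\end{equation}
This always holds for $\beta=1,2$. If $\nu$ is irrational, then it also holds for $\beta=3$, and for $\beta=0$ with odd $L$.

\begin{theorem}
\label{thm:Main2}
Let $\nu>2$, $\beta$ and the parity of $L$ be non-resonant, and let $E,\ell_0>0$. There are $r_0,c>0$ with the following properties.
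\begin{enumerate}
\item[(i)] If $\ell\geqslant\ell_0$ and $r=mL\geqslant r_0$, then $|E_k-E_k^\BY|\leqslant m\,e^{-cr}$ whenever $\min(E_k,E_k^\BY)\leqslant Em$.
\item[(ii)] Fix $r\geqslant r_0$, and let $L,\ell\to\infty$ with $mL=r$. For each $k$ with $\mathcal E_k^\SG(r)\leqslant E$, the limit of $E_k/m$ exists. It differs from $\mathcal E_k^\SG(r)$ by at most $e^{-cr}$.
\end{enumerate}
\end{theorem}

The proof also characterises the limits in (ii) exactly, through a nonlinear integral equation.

\paragraph{Earlier work.} The content of these theorems has long been predicted. The energy density is due to Baxter \cite{Baxter}, the dispersion to Johnson, Krinsky and McCoy \cite{JKM}, and the relation to the sine-Gordon model to Luther \cite{Luther}. The doublet structure and the equations for the internal states were obtained for the XXX and XXZ chains in \cite{FT,BdVV}, and the elliptic $S$-matrix appears in \cite{FIJKMY,Takebe,FR}. Other approaches use the inversion relation \cite{Stroganov,KZ} or nonlinear integral equations \cite{DdV}. These derivations assume a pattern of Bethe roots, analyticity properties of the eigenvalues, or a description of the space of states.

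On the rigorous side, Kozlowski \cite{Kozlowski} obtained the asymptotics of a class of real solutions to the Bethe equations of the XXZ chain. His analysis leaves out complex solutions and does not address whether other low-lying states exist. The recent proof of Gaussian free field convergence in \cite{DKLM} concerns the critical six-vertex model. Algebraic descriptions of the full XYZ spectrum at finite $L$ are given in \cite{Cao,NT}; see also \cite{QSystem}. We are not aware of a published proof of the Bethe--Yang equations, or of their completeness, for the interacting antiferromagnetic chain.

We borrow three ideas. The first is fusion \cite{KRS}. The second is the description of the spectrum by quadratic equations, which comes from the separation of variables \cite{Cao,NT,MN}. The third is the expectation, familiar from field theory \cite{GKV}, that in large volume the fused eigenvalue turns into the transfer matrix of the particles. We prove all the statements about them that we need.

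The article is organised as follows. In \cref{sec:TM}, we bound the fused transfer matrix and characterise the spectrum by quadratic equations. We use the bound in \cref{sec:Zeroes} to locate the zeroes of every low-lying eigenvalue. In \cref{sec:Reduction}, we reduce the eigenvalue problem to $N$ equations for these zeroes. They are exponentially small perturbations of the Bethe--Yang equations, which we analyse in \cref{sec:BY}. We prove the two theorems in \cref{sec:Proofs}, and discuss the cases that remain open in \cref{sec:Conclusion}.

\section{The transfer matrix}
\label{sec:TM}

In this section, we collect estimates for the special functions, and then establish the two properties of the transfer matrix on which the proofs are based.

\subsection{Special functions}

\paragraph{Conventions.} We assume that $\ell\geqslant\ell_0$ and that $\nu$ lies in a compact interval $I\subset(2,\infty)$. The letters $c,C,r_0$ denote positive constants that depend only on $\ell_0$, $I$ and $E$, and so do the constants implied by $\lesssim$ and $\asymp$. We set $\delta=\min(1,\min I-2)/10$ and $r=mL$. Note that $L$ is large whenever $r$ is. Except for \eqref{eqn:Three}, the results of this section only require $\nu>1$. Hence, they also apply to the objects with a tilde.

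We use the standard properties of the multiplicity of an isolated zero of a holomorphic map from $\mathbb C^n$ to $\mathbb C^n$ \cite[Chapter 5]{GH}. A map without zeroes on the boundary of a bounded domain has finitely many zeroes inside. Their number, counted with multiplicity, is constant under deformations that create no zeroes on the boundary.

\paragraph{Theta functions.} The zeroes of $s_0$ form the lattice $\Lambda=\ell\mathbb Z+\i\pi\nu\mathbb Z$. We have $s_0(x+\ell)=-s_0(x)$ and $s_0(x+\i\pi\nu)=\mu(x)s_0(x)$, where $\mu(x)=-e^{(\pi^2\nu-2\pi\i x)/\ell}$. The ratio $s_\beta/s_0$ is multiplied by $\chi$ and $\chi'$ under these two shifts, where
\begin{equation}
(\chi,\chi')=(1,1),\ (1,-1),\ (-1,-1),\ (-1,1)\qquad\text{for }\beta=0,1,2,3 .
\end{equation}
Let $q=e^{-\ell/\nu}$. By Jacobi's imaginary transformation, the functions $e^{x^2/\nu\ell}s_a(x)$, $a=0,1,2,3$, are equal to $\nu\sinh(x/\nu)\Pi^-_2$, $\Pi^-_1$, $\Pi_1^+$ and $\cosh(x/\nu)\Pi^+_2$, where
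\begin{equation}
\Pi^\pm_j=\prod_{n\geqslant0}\frac{1\pm2q^{2n+j}\cosh(2x/\nu)+q^{4n+2j}}{(1\pm q^{2n+j})^2}.
\end{equation}
Let $X=\dist(\Re x,\ell\mathbb Z)$ and $W(x)=\exp(X/\nu-X^2/\nu\ell)$. The product formulas show that, in any fixed horizontal strip,
\begin{equation}
\label{eqn:ThetaBounds}
|s_0(x)|\asymp W(x)\min(1,\dist(x,\Lambda)),\qquad |s_a(x)|\lesssim W(x).
\end{equation}
For bounded real $z$, they also give $|s_0(\i z)|\asymp|\sin(z/\nu)|$, $|s_3(\i z)|\asymp|\cos(z/\nu)|$ and $s_1(\i z)\asymp s_2(\i z)\asymp1$.

The function $\kappa$ is even, $\ell$-periodic, and obeys $\kappa(x+\eta)\kappa(x-\eta)=d(x)$. It has no zeroes or poles for $|\Im x|<\pi/2+\pi\min(1,\nu-1)$. On $\mathbb R$, we have $\ln d=2\ln W+O(1)$, and $\ln W$ is Lipschitz. For $|\Im x|<\pi/2$, the kernel $s\mapsto\Re\rho(x-s)$ is positive, has mass $1/2$ and a bounded first absolute moment about $\Re x$. Hence $|\kappa|\asymp W$ in this strip. The functional equation extends this to
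\begin{equation}
\label{eqn:KappaBound}
|\kappa(x)|\asymp W(x),\qquad |R(x)|\lesssim1\qquad\text{for }|\Im x|\leqslant\pi/2+3\delta .
\end{equation}

\paragraph{The Blaschke factor.} Let $b(x)=\vartheta_1(\pi x/\ell,e^{-2\pi^2/\ell})/\vartheta_4(\pi x/\ell,e^{-2\pi^2/\ell})$. This odd function does not depend on $\nu$. Its logarithmic derivative is $\sum_n1/\sinh(x+n\ell)$, and
\begin{equation}
\label{eqn:b}
\begin{gathered}
b(x+\ell)=-b(x),\qquad b(x+\i\pi)=1/b(x),\qquad b(x+\ell/2+\eta)=e^{-\i p(x)},\\
|b(x)|=\prod_{n\in\mathbb Z}|\tanh((x+n\ell)/2)| .
\end{gathered}
\end{equation}
Since $-\ln|\tanh(x/2)|=\operatorname{artanh}(\cos\Im x/\cosh\Re x)$, we obtain
\begin{equation}
\label{eqn:bBound}
|b(x+\ell/2)|^{\pm1}\leqslant e^{-\varepsilon(\Re x)|\cos\Im x|},
\end{equation}
with the upper sign for $|\Im x|\leqslant\pi/2$ and the lower sign for $\pi/2\leqslant|\Im x|\leqslant\pi$. The function $\varepsilon$ is a multiple of a shifted Jacobi function $\mathrm{dn}$. It obeys $m\leqslant\varepsilon(\theta)\asymp m\cosh\theta$ for $-\ell/2\leqslant\theta\leqslant\ell/2$, and $|\varepsilon'(x)|\lesssim\varepsilon(\Re x)$ for $|\Im x|\leqslant\pi/4$. For $u=(u_1,\dots,u_n)$, we write $B_u(x)=\prod_jb(x-u_j)$.

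\begin{lemma}
\label{lem:Outer}
The function $\kappa^\circ(x)=\kappa(x)b(x-\eta)$ has no zeroes or poles for $\pi/2<\Im x<\pi\nu-\pi/2$, and
\begin{equation}
\kappa^\circ(x+\i\pi\nu)=\mu(x)\k                appa(x)b(x+\eta).
\end{equation}
\end{lemma}
\begin{proof}
We write $[z]$ for the point $\i\pi z$ modulo $\ell$, and $A^\pm(z)=\sum_{n\geqslant0}(-1)^n[z\pm n]$. By the functional equation, the divisor of $\kappa$ is
\[
\sum_{k\geqslant0}\big(A^+(k\nu+\tfrac32)+A^-(-k\nu-\tfrac32)\big)+\sum_{k\geqslant1}\big(A^+(k\nu-\tfrac12)+A^-(\tfrac12-k\nu)\big).
\]
The divisor of $b(x-\eta)$ is $A^-(\frac12)-A^+(\frac32)$. The sum of the two avoids the interval $\frac12<z<\nu-\frac12$ and is invariant under $z\to\nu-z$. Since $\kappa(x)b(x+\eta)=-\kappa^\circ(-x)$, the ratio $f$ of the two sides of the identity has no zeroes or poles. It is $\ell$-periodic and obeys $f(x+\eta)f(x-\eta)=1$. Hence, it is constant. Its value at $x=-\i\pi\nu/2$ is one.
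\end{proof}

\subsection{Fusion}

\paragraph{Transfer matrix.} The matrices $\cL(x+\eta)$ obey the Yang--Baxter equation \cite{Sklyanin}. Let $P$ be the permutation operator and $P^-=(1-P)/2$. We have
\begin{equation}
\label{eqn:LProps}
\cL(\eta)=2P,\quad \cL(-\eta)=-4P^-,\quad \cL(\eta+x)\cL(\eta-x)=d(x),\quad \cL(x)^\dagger=\cL(-\bar x).
\end{equation}
In particular, $R(\eta)=P$, and $R(\eta+x)$ is unitary for real $x$. For $\beta\neq0$, let $K=\i\sigma^\beta$ and $F=1$. For $\beta=0$, let $K=1$ and $F=\sigma^1_1\cdots\sigma^1_n$. The transfer matrix for $n$ sites with the inhomogeneities $u_1,\dots,u_n$ is
\begin{equation}
\bt(x)=\i^nF\operatorname{tr}_0\big(K_0R_{0n}(x-u_n)\cdots R_{01}(x-u_1)\big).
\end{equation}
These matrices commute. For real $u$, they obey $\bt(x)^\dagger=\bt(\bar x)$, because $\sigma^2\bar K\sigma^2=K$. The operators
\begin{equation}
\label{eqn:Sj}
\bS_j=\bt(u_j+\eta)=\i^nF\,R_{j,j-1}\cdots R_{j,1}K_jR_{j,n}\cdots R_{j,j+1},
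\end{equation}
where $R_{j,k}=R_{j,k}(u_j-u_k+\eta)$, are then unitary.

Let $\mathcal V(u)$ be the $n$-dimensional space of functions $t=T/\prod_j\kappa(x-u_j)$, where $T$ is entire and
\begin{equation}
\label{eqn:Multipliers}
T(x+\ell)=(-1)^n\chi\,T(x),\qquad T(x+\i\pi\nu)=\chi'\,T(x)\prod_j\mu(x-u_j).
\end{equation}
The entries and the eigenvalues of $\bt(x)$ belong to $\mathcal V(u)$. This follows from $\cL(x+\ell)=-\sigma^1_0\cL(x)\sigma^1_0$ and $\cL(x+\i\pi\nu)=\mu(x)\sigma^3_0\cL(x)\sigma^3_0$.

We call the case $n=L$, $u_1=\dots=u_L=-\ell/2$ \textit{homogeneous}. Since $\i PR'(\eta)=\sum_aJ_a\sigma^a\otimes\sigma^a-e$, the usual calculation \cite{Baxter} gives in this case
\begin{equation}
\label{eqn:HFromT}
H=\i\,\bt(\eta-\ell/2)^{-1}\bt'(\eta-\ell/2).
\end{equation}

\begin{proposition}
\label{prop:Fusion}
Let $\mathbf y(x)=\bt(x+\eta)\bt(x-\eta)-1$. For nearly real $u$, the ratio $\mathbf y/B_u$ is holomorphic near the real axis. If $\nu>2$ and $u$ is real, then
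\begin{equation}
\label{eqn:Three}
\|\mathbf y(x)\|\leqslant3\qquad\text{for }|\Im x|=\pi/2 .
\end{equation}
\end{proposition}
\begin{proof}
Label two auxiliary spaces by $0$ and $0'$, and let $M_j(x)=\cL_{0j}(x+\eta)\cL_{0'j}(x-\eta)$. We have
\[
\bt(x+\eta)\bt(x-\eta)=\operatorname{tr}_{00'}\Big(K_0K_{0'}\prod_{j=n}^1\frac{-M_j(x-u_j)}{d(x-u_j)}\Big).
\]
On the singlet $|s\rangle$ of the auxiliary spaces, $\cL_{0'j}(z)$ acts like $-\cL_{0j}(-z)$. Hence $M_j(x)|s\rangle=-d(x)|s\rangle$, and the singlet contributes $1$ to the trace. It follows that $\mathbf y(x)$ is the trace over the three-dimensional quotient by the singlet. The image of $M_j(0)=-8P^-_{00'}P_{0j}$ lies in the singlet. Thus, the $j$-th factor vanishes on the quotient at $x=u_j$. This proves the first statement.

For real $z$, let $\check R(z)=P\cL(\eta+\i z)$. These Hermitian matrices have common eigenvectors, and obey $\check R(0)=2$ and $\check R(z)\check R(-z)=d(\i z)$. For $\nu>2$, the function $d(\i z)$ has no zeroes on $[0,\pi)$ and a simple zero at $z=\pi$. Hence, $\check R(z)$ is positive definite on $[0,\pi)$. Since $\check R(-\pi)=4P^-$, the matrix $\check R=\check R(\pi)$ vanishes on the singlet and is positive definite on its orthogonal complement. It therefore defines a scalar product on the quotient.

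The Yang--Baxter equation gives $\check R_{00'}M_j(x)=\cL_{0j}(x-\eta)\cL_{0'j}(x+\eta)\check R_{00'}$. For $\Im x=\pi/2$, we have $M_j(x)^\dagger=\cL_{0'j}(\eta-x)\cL_{0j}(3\eta-x)$. Using \eqref{eqn:LProps}, we find
\[
M_j(x)^\dagger\check R_{00'}M_j(x)=d(x-2\eta)d(x)\check R_{00'}=|d(x)|^2\check R_{00'} .
\]
Thus, $M_j/d$ is an isometry for the new scalar product, and so is $K_0K_{0'}$. The partial trace of an isometry over a three-dimensional space has norm at most three. The case $\Im x=-\pi/2$ follows from $\mathbf y(x)^\dagger=\mathbf y(\bar x)$.
\end{proof}

\subsection{The quadratic equations}

In this section, the $u_j$ are distinct modulo $\ell$ and $|\Im u_j|<\delta$. Moreover, we assume that
\begin{equation}
\label{eqn:NonResn}
s_\beta(k\eta)\neq0\qquad\text{for }k=-n,-n+2,\dots,n .
\end{equation}
For a sequence of signs $\sigma\in\{\pm\}^n$, let $x_j=u_j+\sigma_j\eta$ and $a=\eta\sum_j\sigma_j$. A non-zero solution of \eqref{eqn:Multipliers} has $n$ zeroes modulo $\Lambda$, whose sum differs from $\sum_ju_j$ by a zero of $s_\beta$. By \eqref{eqn:NonResn}, it cannot vanish at all the $x_j$. Hence, each $t\in\mathcal V(u)$ obeys
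\begin{equation}
\label{eqn:Interpolation}
\begin{gathered}
t(x)=\sum_{j=1}^ne_{\sigma,j}(x)\,t(x_j),\\
e_{\sigma,j}(x)=\frac{s_\beta(x-x_j+a)}{s_\beta(a)}\prod_{k\neq j}\frac{s_0(x-x_k)}{s_0(x_j-x_k)}\prod_{k}\frac{\kappa(x_j-u_k)}{\kappa(x-u_k)} .
\end{gathered}
\end{equation}
We use $v_j=t(u_j+\eta)$ as coordinates on $\mathcal V(u)$, and define
\begin{equation}
Q_j(v)=t(u_j+\eta)t(u_j-\eta)-1 .
\end{equation}
By \cref{prop:Fusion}, each joint eigenvalue of $\bS=(\bS_1,\dots,\bS_n)$ is a zero of $Q$. The next proposition is a quantitative converse.

\begin{proposition}
\label{prop:SoV}
\begin{enumerate}
\item[(i)] The zeroes of $Q$ are the joint eigenvalues of $\bS$, with the same multiplicities. They are simple for a dense set of real parameters $(\ell,\nu,u)$.
\item[(ii)] Let $M\geqslant1$ be a bound on $|v|$ and on all $|e_{\sigma,j}(u_k+\eta)|$. If $|Q(v)|\leqslant1$, then $v$ is within $C_nM|Q(v)|^{2^{-n}}$ of a joint eigenvalue, where $C_n$ depends only on $n$.
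\end{enumerate}
\end{proposition}
\begin{proof}
First, we show that the joint spectrum is generically simple. Regard $\eta$ in $\cL$ and in \eqref{eqn:Sj} as a free parameter, at fixed $\Lambda$. If $\beta\neq0$ and $\eta\to0$, then $\bS_j$ tends to $K_j$ after a rescaling. If $\beta=0$, then $n$ is odd by \eqref{eqn:NonResn}. For $\eta\to\ell/2$, the rescaled $\bS_j$ then tends to $F\prod_{k\neq j}\sigma^1_j\sigma^1_k=\sigma_j^1$. Both limits have $2^n$ distinct joint eigenvalues. By analyticity, the same is true for a dense set of real $(\ell,\nu,u)$.

Second, for any $t\in\mathcal V(u)$, let $\psi_\sigma=\prod_{j:\sigma_j=-}v_j$, and let $\sigma^{(j)}$ be $\sigma$ with its $j$-th sign reversed. It follows from \eqref{eqn:Interpolation} that
\[
t(x)\psi_\sigma=\sum_{j:\sigma_j=+}e_{\sigma,j}(x)\psi_{\sigma^{(j)}}+\sum_{j:\sigma_j=-}e_{\sigma,j}(x)(1+Q_j(v))\psi_{\sigma^{(j)}} .
\]
We set $x=u_k+\eta$, multiply by arbitrary numbers $z_k$ and sum over $k$. Since $\psi_{+\cdots+}=1$, this shows that $z\cdot v$ is an eigenvalue of an explicit $2^n\times2^n$ matrix $A_z(Q(v))$, which is affine in $Q(v)$. For generic parameters, the $2^n$ distinct eigenvalues of $z\cdot\bS$ are therefore eigenvalues of $A_z(0)$. By analyticity,
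\begin{equation}
\label{eqn:CharPoly}
\det(X-A_z(0))=\det(X-z\cdot\bS)
\end{equation}
for all admissible parameters.

Third, let $v^{(1)},\dots,v^{(2^n)}$ be the joint eigenvalues. For $|z|=1$, \eqref{eqn:CharPoly} gives
\[
\prod_i|z\cdot(v-v^{(i)})|=|\det(z\cdot v-A_z(0))-\det(z\cdot v-A_z(Q(v)))|\leqslant C_nM^{2^n}|Q(v)| .
\]
We can choose $z$ such that $|z\cdot(v-v^{(i)})|\geqslant|v-v^{(i)}|/C_n$ for all $i$. This proves (ii). In particular, every zero of $Q$ is a joint eigenvalue.

Finally, let the joint spectrum be simple, and let $\dot v$ be in the kernel of the Jacobian of $Q$ at a zero $v$. Differentiating the eigenvalue equation, we find $(A_z(0)-z\cdot v)\dot\psi=(z\cdot\dot v)\psi$. For generic $z$, the eigenvalue $z\cdot v$ is simple, and hence $z\cdot\dot v=0$. Thus $\dot v=0$, and the zero is simple. The equality of the multiplicities for all parameters follows by continuity.
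\end{proof}

\section{The zeroes of the eigenvalues}
\label{sec:Zeroes}

In this section, $t$ is an eigenvalue of the homogeneous transfer matrix, and $E_t$ is the corresponding eigenvalue of $H$. We write $\fb(x)=b(x+\ell/2)^L$ and
\begin{equation}
\label{eqn:Defg}
t(x+\eta)t(x-\eta)=1+y(x),\qquad y=\fb g .
\end{equation}
By \cref{prop:Fusion}, $g$ is holomorphic for $|\Im x|<\pi$. It obeys $g(x+\ell)=(-1)^Lg(x)$. Since $|\fb|=1$ for $|\Im x|=\pi/2$, the maximum principle gives
\begin{equation}
\label{eqn:gBound}
|g(x)|\leqslant3\qquad\text{for }|\Im x|\leqslant\pi/2 .
\end{equation}
We stress that this holds for every eigenvalue.

We also need the behaviour of $t$ outside this strip. By \cref{lem:Outer} and \eqref{eqn:Multipliers}, the function $\Gamma(x)=t(x+\eta)/\fb(x)$ is holomorphic for $0<\Im x<\pi\tilde\nu$, where $\tilde\nu=\nu-1$. Moreover,
\begin{equation}
\label{eqn:Gluing}
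\Gamma(x)\,t(x-\eta)=g(x)+\frac1{\fb(x)}=\chi'\,\Gamma(x+\i\pi\tilde\nu)\,t(x+\eta).
\end{equation}
These relations are the origin of the shift from $\nu$ to $\nu-1$.

\begin{lemma}
\label{lem:Separation}
Let $|\Im\theta|\lesssim1/r$ and $\varepsilon(\Re\theta)\lesssim m$. Let $f$ be holomorphic for $|x-\theta|<\delta$, with $|f|\lesssim1$ and $|f(\theta)|\gtrsim1$. For $r\geqslant r_0$, the zeroes of $1+e^{-\i Lp(x)}f(x)$ in a disc $|x-\theta|<c$ are simple, and the real parts of any two of them differ by at least $c/r$.
\end{lemma}
\begin{proof}
On a small disc, $\ln f$ has a bounded derivative. Hence, the derivative of $\psi=Lp+\i\ln f$ differs from the constant $L\varepsilon(\Re\theta)\asymp r$ by at most a quarter of that constant. The zeroes are the solutions of $\psi\in\pi+2\pi\mathbb Z$.
\end{proof}

\begin{proposition}
\label{prop:Zeroes}
Let $r\geqslant r_0$, and let $\theta_1,\dots,\theta_N$ be the zeroes of $t$ with $|\Im\theta_j|\leqslant\pi/2$ and $-\ell/2\leqslant\Re\theta_j<\ell/2$. Then $N$ obeys \eqref{eqn:Parity}, and
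\begin{gather}
\label{eqn:Factorisation}
t=\pm B_\theta\,e^h,\qquad h=\rho*\ln(1+y),\\
\label{eqn:Energy}
E_t=\sum_{j=1}^N\varepsilon(\theta_j)-\frac1{2\pi}\int_{\mathbb R}\frac{\cosh(s+\ell/2)}{\sinh^2(s+\ell/2)}\ln(1+y(s))\,\diff s=\sum_{j=1}^N\varepsilon(\theta_j)+O(me^{-cr}).
\end{gather}
If $E_t\leqslant(E+5)m$, then the $\theta_j$ are real, their distances modulo $\ell$ are at least $c/r$, and $|g(x)|\lesssim1$ for $|\Im x|\leqslant\pi/2+2\delta$.
\end{proposition}
\begin{proof}
First, the zeroes are symmetric under complex conjugation. If $\Im\theta_j\geqslant0$, then $y(\theta_j-\eta)=-1$ together with \eqref{eqn:bBound} and \eqref{eqn:gBound} gives $1\leqslant3e^{-r\sin\Im\theta_j}$. Hence $|\Im\theta_j|\lesssim1/r$ for all $j$.

The function $t/B_\theta$ is holomorphic and non-zero on the closed strip, and real on $\mathbb R$. It has constant sign on $\mathbb R$, and is thus $\ell$-periodic. This gives $(-1)^N=(-1)^L\chi$, which is \eqref{eqn:Parity}. Writing it as $\pm e^h$, we find $h(x+\eta)+h(x-\eta)=\ln(1+y(x))$ for real $x$. A Fourier expansion leads to \eqref{eqn:Factorisation}, and \eqref{eqn:HFromT} to the first equality in \eqref{eqn:Energy}.

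We have $b(z)^2\cosh z/\sinh^2z\leqslant1/\cosh z$ for real $z$, by \eqref{eqn:b}. Hence, the integral in \eqref{eqn:Energy} is bounded by
\begin{equation}
\label{eqn:EnergyError}
C\int_{-\ell/2}^{\ell/2}\varepsilon(s)e^{-(L-2)\varepsilon(s)}\diff s\lesssim me^{-cr}.
\end{equation}

Second, let $E_t\leqslant(E+5)m$. Since $\Re\varepsilon(\theta_j)\geqslant\varepsilon(\Re\theta_j)/2$, we obtain $N\lesssim1$ and $\varepsilon(\Re\theta_j)\lesssim m$. On the lines $\Im x=\pi/2$ and $\Im x=\pi\tilde\nu-\pi/2$, the relations \eqref{eqn:Gluing} give $|\Gamma(x)|\leqslant4/|t(\Re x)|$. By \eqref{eqn:Factorisation}, the integral of $\big|\ln|t|\big|$ over a real period is bounded. The function $\ln|\Gamma|$ is subharmonic and $\ell$-periodic, so it is at most the Poisson integral of its boundary values. Therefore, $|\Gamma|\lesssim1$ on the line $\Im x=\pi/2+2\delta$. By \eqref{eqn:Gluing}, $g$ is bounded on this line. Reflection and the maximum principle extend the bound to the strip.

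Third, $y(\theta_j\pm\eta)=-1$ implies $g(\theta_j+\eta)g(\theta_j-\eta)=1$, and hence $|g(\theta_j+\eta)|\gtrsim1$. We apply \cref{lem:Separation} to
\[
t(x)t(x+2\eta)=1+e^{-\i Lp(x)}g(x+\eta).
\]
It shows that the zeroes are simple and separated. It also shows that $\bar\theta_j=\theta_j$, since these two zeroes have the same real part.
\end{proof}

\section{From spins to kinks}
\label{sec:Reduction}

In this section, we show that the zeroes $\theta_1,\dots,\theta_N$ determine a low-lying eigenvalue up to sign. We derive $N$ equations for them, and show that these equations count the eigenstates correctly.

\subsection{An integral equation}

\paragraph{Setting.} For each $N$ that obeys \eqref{eqn:Parity}, we consider the open set
\begin{equation}
\cD=\Big\{\theta\in\mathbb C^N:\ |\Im\theta_j|<\frac1r,\ \ \dist(\theta_j-\theta_k,\ell\mathbb Z)>\frac1{r^2}\ \ (j\neq k),\ \ \sum_j\varepsilon(\Re\theta_j)<(E+4)m\Big\}.
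\end{equation}
It is empty unless $N<E+4$. We identify points that differ by permutations or by shifts of the $\theta_j$ by multiples of $\ell$, and work with local representatives.

From now on, we exclude the case of $\beta=0$ and even $L$. Let $\mathcal R$ be the set of $\nu\geqslant2$ for which $\tilde s_\beta(k\eta)=0$ for some integer $k\equiv N\bmod2$ with $|k|\leqslant E+4$. This set is finite and independent of $\ell$. It contains no non-resonant $\nu$. Indeed, it is empty for $\beta=1,2$. For $\beta=0$, a point of $\mathcal R$ obeys $k/2=j(\nu-1)$, and for $\beta=3$ it obeys $k/2=(j+\frac12)(\nu-1)$, with $j\in\mathbb Z$. By \eqref{eqn:Parity}, both relations contradict \eqref{eqn:NonRes}. We assume that
\begin{equation}
\label{eqn:Alpha}
\dist(\nu,\mathcal R)\geqslant e^{-\alpha r},
\end{equation}
where $\alpha>0$ is a small constant. Then $|\tilde s_\beta(k\eta)|\gtrsim e^{-\alpha r}$ for all these $k$.

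For $\theta\in\cD$, we define
\begin{equation}
v_j(\theta)=-\frac1{\fb(\theta_j+\eta)}=-e^{\i Lp(\theta_j)},
\end{equation}
so that $|v_j(\theta)|\asymp1$. We apply \cref{sec:TM} to $N$ sites with the parameter $\tilde\nu$ and the inhomogeneities $\theta$. Let $\tilde t_\theta\in\tilde{\mathcal V}(\theta)$ be the function with $\tilde t_\theta(\theta_j+\eta)=v_j(\theta)$. It does not depend on the representative of $\theta$. By \eqref{eqn:Interpolation}, we have
\begin{equation}
\tilde t_\theta(x)=w(x)\sum_{j=1}^N\frac{v_j(\theta)\,\mathcal C(x-\theta_j-\eta)}{w'(\theta_j+\eta)},
\end{equation}
where
\begin{equation}
w(x)=\prod_{j=1}^N\frac{\tilde s_0(x-\theta_j-\eta)}{\tilde\kappa(x-\theta_j)},\qquad \mathcal C(x)=\frac{\tilde s_\beta(x+N\eta)}{\tilde s_0(x)\,\tilde s_\beta(N\eta)} .
\end{equation}
The kernel $\mathcal C$ has residue one at $x=0$. It is multiplied by $\chi$ and $\chi'e^{-2\pi\i N\eta/\ell}$ under shifts by $\ell$ and $\i\pi\tilde\nu$.

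Let $\mathcal B$ be the space of bounded holomorphic functions $g$ on $|\Im x|<\pi/2+2\delta$ with $g(x+\ell)=(-1)^Lg(x)$, equipped with the supremum norm. For $g\in\mathcal B$ with $|\fb g|<1$ near $\mathbb R$, we set $h=\rho*\ln(1+\fb g)$ and
\begin{equation}
j_\pm(x)=e^{-h(x\mp\eta)}\Big(g(x)+\frac1{\fb(x)}\Big)-g(x),\qquad \frac\pi2+\delta\leqslant\pm\Im x<\frac\pi2+2\delta .
\end{equation}
The integral equation is
\begin{equation}
\label{eqn:NLIE}
g(x)=\tilde t_\theta(x)-\frac{w(x)}{2\pi\i}\sum_\pm\pm\int_{\pm\i\tau-\ell/2}^{\pm\i\tau+\ell/2}\mathcal C(x-z)\frac{j_\pm(z)}{w(z)}\,\diff z .
\end{equation}
Here, $\tau$ is any number in $[\pi/2+\delta,\pi/2+2\delta)$ with $\tau>|\Im x|$. The integrands are $\ell$-periodic, so that the choice of $\tau$ is immaterial.

\begin{lemma}
\label{lem:Contraction}
There is $c_1>0$ such that the following holds for all sufficiently small $\alpha$ and $r\geqslant r_0(\alpha)$. For each $\theta\in\cD$, the equation \eqref{eqn:NLIE} has a unique solution $g_\theta$ with $\|g_\theta\|\leqslant e^{3\alpha r}$. It is holomorphic in $\theta$, and $\|g_\theta-\tilde t_\theta\|\leqslant e^{-2c_1r}$.
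\end{lemma}
\begin{proof}
By \eqref{eqn:ThetaBounds} and \eqref{eqn:KappaBound}, $|w|\lesssim1$ on the strip, $|w|\gtrsim1$ on the contours, and $|w'(\theta_j+\eta)|\gtrsim r^{-2N}$. Moreover, $|\mathcal C(x)|\lesssim e^{\alpha r}/\min(1,\dist(x,\tilde\Lambda))$. Hence $\|\tilde t_\theta\|\leqslant e^{2\alpha r}$.

Let $\|g\|\leqslant2e^{3\alpha r}$. By \eqref{eqn:bBound}, both the supremum and the integral over a period of $|\fb|$ on $\mathbb R$, and of $1/|\fb|$ on the contours, are at most $e^{-cr}$. The same quantities are thus at most $Ce^{3\alpha r-cr}$ for $|h(z\mp\eta)|$, and at most $Ce^{6\alpha r-cr}$ for $|j_\pm(z)|$. Here, $c$ does not depend on $\alpha$.

If $|\Im x|\leqslant\pi/2+3\delta/2$, we take $\tau=\pi/2+7\delta/4$. Otherwise, we move the contours to $\tau=\pi/2+\delta$ and pick up a residue of modulus $|j_\pm(x)|$. In both cases, $x-z$ stays at a distance at least $\delta/4$ from $\tilde\Lambda$. Hence, for small $\alpha$, the integral term in \eqref{eqn:NLIE} has norm at most $e^{-2c_1r}$. It is holomorphic in $(g,\theta)$. By Cauchy's estimate, it is a contraction on the ball of radius $e^{3\alpha r}$, and the right-hand side of \eqref{eqn:NLIE} maps this ball to itself.
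\end{proof}

We define two holomorphic maps from $\cD$ to $\mathbb C^N$ by
\begin{equation}
\Phi_j(\theta)=1+\fb(\theta_j-\eta)\,g_\theta(\theta_j-\eta),\qquad \Phi^0_j(\theta)=1+\fb(\theta_j-\eta)\,\tilde t_\theta(\theta_j-\eta).
\end{equation}
\Cref{lem:Contraction} implies that
\begin{equation}
\label{eqn:PhiClose}
|\Phi-\Phi^0|\leqslant e^{-c_1r}\qquad\text{on }\cD .
\end{equation}

\subsection{Counting the eigenstates}

\begin{proposition}
\label{prop:Necessary}
Let $t$ be an eigenvalue of the homogeneous transfer matrix whose zeroes in $|\Im x|\leqslant\pi/2$ form a point $\theta\in\cD$. Then $g=g_\theta$ and $\Phi(\theta)=0$.
\end{proposition}
\begin{proof}
All conclusions of \cref{prop:Zeroes} apply. Replacing $t$ by $-t$ does not change $g$, so we may assume that $t=B_\theta e^h$. We define
\[
f_{\rm in}(x)=\frac{g(x)}{w(x)},\qquad f_{\rm out}(x)=\frac{\Gamma(x)B_\theta(x-\eta)}{w(x)}=\Gamma(x)\prod_j\frac{\tilde\kappa^\circ(x-\theta_j)}{\tilde s_0(x-\theta_j-\eta)} .
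\]
Both functions are multiplied by $\chi$ under a shift by $\ell$. For $|\Im x|\leqslant\tau$, the only poles of $f_{\rm in}$ modulo $\ell$ are at $\theta_j+\eta$. Their residues are $v_j(\theta)/w'(\theta_j+\eta)$, because $y(\theta_j+\eta)=-1$. By \cref{lem:Outer}, $f_{\rm out}$ is holomorphic for $\tau\leqslant\Im x\leqslant\pi\tilde\nu-\tau$. The same lemma and \eqref{eqn:Gluing} give
\begin{equation}
\label{eqn:Jumps}
\begin{aligned}
f_{\rm out}(x)&=f_{\rm in}(x)+j_+(x)/w(x)&&\text{for }\Im x=\tau,\\
f_{\rm out}(x+\i\pi\tilde\nu)&=\chi'e^{-2\pi\i N\eta/\ell}\big(f_{\rm in}(x)+j_-(x)/w(x)\big)&&\text{for }\Im x=-\tau .
\end{aligned}
\end{equation}
We apply the residue theorem in $z$ to $\mathcal C(x-z)f_{\rm in}(z)$ and $\mathcal C(x-z)f_{\rm out}(z)$ on the two annuli, and add the results. By \eqref{eqn:Jumps}, the sum is \eqref{eqn:NLIE}. Since $\|g\|\lesssim1$, we have $g=g_\theta$. Finally, $\Phi(\theta)=0$ is the relation $y(\theta_j-\eta)=-1$.
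\end{proof}

\begin{proposition}
\label{prop:Counting}
Let $U$ be an open set whose closure lies in $\cD$, such that $\Phi$ has no zeroes on $\partial U$. The number of eigenstates of the homogeneous transfer matrix whose zeroes form a point of $U$ is twice the number of zeroes of $\Phi$ in $U$, counted with multiplicity.
\end{proposition}
\begin{proof}
We keep $L$ fixed and move $(\ell,\nu,u)$ to nearby real values for which the $u_j$ are distinct, \eqref{eqn:NonResn} holds for $n=L$, and the joint spectrum is simple. This is possible by \cref{prop:SoV}. We replace $\fb$ by $B_u$ throughout. If the change is small enough, then \cref{lem:Contraction} still holds on $\bar U$. The solution $g_\theta$ depends continuously on the parameters, by Montel's theorem and uniqueness. Hence, the number of zeroes of $\Phi$ in $U$ is unchanged. We show that, for the new parameters, these zeroes are simple and each gives two eigenvalues.

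First, let $\theta\in U$ be arbitrary, $g=g_\theta$, $y=\fb g$ and $t=B_\theta e^h$. The function $\ln(1+y)$ is holomorphic for $|\Im x|<\delta$. Hence, $t$ is holomorphic for $|\Im x|<\pi/2+\delta$ and obeys \eqref{eqn:Defg}. We use \eqref{eqn:Defg} to continue $t$ to $|\Im x|<\pi+2\delta$. This creates no poles in the upper half-plane, because \eqref{eqn:NLIE} implies $g(\theta_j+\eta)=v_j(\theta)$, that is, $y(\theta_j+\eta)=-1$. In the lower half-plane, it creates at most simple poles at $\theta_j-\i\pi$, with residues proportional to $\Phi_j(\theta)$.

Next, we divide the right-hand side of \eqref{eqn:NLIE} by $w$ and evaluate it for $\tau<\Im x<\pi\tilde\nu-\tau$. This defines a holomorphic function $f_{\rm out}$, which obeys \eqref{eqn:Jumps} by the Plemelj formula. Hence, $\Gamma(x)=f_{\rm out}(x)w(x)/B_\theta(x-\eta)$ is holomorphic there and obeys \eqref{eqn:Gluing} near the two contours. By \cref{lem:Outer}, $T=t\prod_k\kappa(x-u_k)$ therefore extends to a meromorphic function on $\mathbb C$ that obeys \eqref{eqn:Multipliers}. Its only possible poles modulo $\Lambda$ are those at $\theta_j-\i\pi$. Moreover, $t(u_k+\eta)t(u_k-\eta)=1$, since $\fb(u_k)=0$. If $\Phi(\theta)=0$, then $\pm t\in\mathcal V(u)$ thus solve the quadratic equations. By \cref{prop:SoV}, they are eigenvalues.

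Second, let $\dot\theta$ be in the kernel of the Jacobian of $\Phi$ at a zero $\theta$. Let $t_s$ be the function just constructed for the point $\theta+s\dot\theta$. The residues at its poles near $\theta_j-\i\pi$ are $O(s^2)$. Hence, $\dot t=\partial_st_s|_{s=0}$ belongs to $\mathcal V(u)$ and solves the linearised quadratic equations. As the zeroes of $Q$ are simple, $\dot t=0$. Differentiating $t_s(\theta_j+s\dot\theta_j)=0$, we obtain $\dot\theta=0$. Thus, the zeroes of $\Phi$ are simple.

Finally, we let the parameters return to their homogeneous values. The eigenvalues that we have constructed accumulate only at homogeneous eigenvalues whose zeroes form a point of $\bar U$. By \cref{prop:Necessary}, this point is in $U$. Conversely, consider an eigenvalue for the new parameters that is close to a homogeneous eigenvalue with zeroes in $U$. By continuity, it also has zeroes in $U$, the factorisation \eqref{eqn:Factorisation} and a bounded function $g$. The proof of \cref{prop:Necessary} shows that it is one of the eigenvalues constructed above. The continuity of the joint spectrum concludes the proof.
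\end{proof}

For $N=0$, the set $\cD$ is a point and $\tilde t_\theta=0$. The proposition then yields the two vacua $t=\pm e^h$. As a check, let $\nu=3$, $\beta=3$ and $L$ be odd. Then $\mathcal C$ and $1/\fb$ both have the period $2\pi\i$, and $g=0$ solves \eqref{eqn:NLIE} by Cauchy's theorem. Thus $t=\pm1$, in agreement with the factorised eigenvalue of \cite{HL1}.

\section{The Bethe--Yang equations}
\label{sec:BY}

In this section, we show that the zeroes of $\Phi^0$ are the solutions of the Bethe--Yang equations, and that they are stable under exponentially small perturbations.

Let $\tilde\bS(\theta)$ be the family \eqref{eqn:Sj} for $N$ sites, the parameter $\tilde\nu$ and the inhomogeneities $\theta$. For real $\theta$, the equations \eqref{eqn:BY} read $e^{\i Lp(\theta_j)}\tilde\bS_j(\theta)^\dagger|\Psi\rangle=-|\Psi\rangle$. Hence, the solutions of multiplicity $D$ are the points at which $v(\theta)$ is a joint eigenvalue of $\tilde\bS(\theta)$ of multiplicity $D$. Furthermore, we have
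\begin{equation}
\label{eqn:PhiQ}
\Phi^0(\theta)=-\tilde Q(v(\theta)).
\end{equation}
By \cref{prop:SoV}, the real zeroes of $\Phi^0$ are therefore exactly the solutions in $\cD$.

We repeatedly use the following consequence of \eqref{eqn:KappaBound}. Let $\theta'$ be real and $\theta$ be close to $\theta'$. Then $\|\tilde\bS_j(\theta)-\tilde\bS_j(\theta')\|\lesssim|\theta-\theta'|$. A joint eigenvector of $\tilde\bS(\theta)$ is thus an approximate joint eigenvector of the commuting unitary operators $\tilde\bS_j(\theta')$. Hence,
\begin{equation}
\label{eqn:Lipschitz}
\text{each joint eigenvalue of $\tilde\bS(\theta)$ is within $C|\theta-\theta'|$ of one of $\tilde\bS(\theta')$.}
\end{equation}
In contrast, $v(\theta)$ varies at a rate of order $r$.

\begin{lemma}
\label{lem:Sparse}
Let $r\geqslant r_0$, and consider the solutions with $\sum_j\varepsilon(\theta_j)\leqslant(E+5)m$. The rapidities of each of them have distances at least $c/r$ modulo $\ell$. Any ball of radius $c/r$ contains at most $2^N$ of them.
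\end{lemma}
\begin{proof}
The space of solutions $|\Psi\rangle$ of \eqref{eqn:BY} is invariant under $\tilde\bt(x)$. Hence, it contains a common eigenvector, with an eigenvalue $\tilde t$. This function is bounded for $|\Im x|\leqslant\pi/2+2\delta$, and the $\ell$-periodic function $1+e^{-\i Lp(x)}\tilde t(x+\eta)$ vanishes at all $\theta_j$. The first statement follows from \cref{lem:Separation}.

Let $\theta\neq\theta'$ be two solutions in such a ball, with unit vectors $|\Psi\rangle$ and $|\Psi'\rangle$. We have
\[
(v_j(\theta)-v_j(\theta'))\langle\Psi|\Psi'\rangle=\langle\Psi|\tilde\bS_j(\theta)-\tilde\bS_j(\theta')|\Psi'\rangle
\]
and $|v(\theta)-v(\theta')|\gtrsim r|\theta-\theta'|$. Thus $|\langle\Psi|\Psi'\rangle|\lesssim1/r$. For large $r$, any $2^N+1$ such vectors would be linearly independent.
\end{proof}

\begin{lemma}
\label{lem:Stability}
For $\nu\notin\mathcal R$ and $r\geqslant r_0$, all zeroes of $\Phi^0$ are real. If \eqref{eqn:Alpha} holds with a sufficiently small $\alpha$, then there is $c_2>0$ such that each $\theta\in\cD$ with $|\Phi^0(\theta)|\leqslant e^{-c_1r}$ is at a distance less than $e^{-c_2r}$ from a solution.
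\end{lemma}
\begin{proof}
Let $\Delta(\theta)$ be the distance from $v(\theta)$ to the joint spectrum of $\tilde\bS(\theta)$. By \eqref{eqn:Lipschitz}, the components of the joint eigenvalues have the modulus $1+O(|\Im\theta|)$. On the other hand, $\big||v_j(\theta)|-1\big|\gtrsim r|\Im\theta_j|$. For large $r$, we obtain
\begin{equation}
r|\Im\theta|\lesssim\Delta(\theta),\qquad \Delta(\Re\theta)\lesssim\Delta(\theta).
\end{equation}
The first statement follows, because $\Delta$ vanishes at the zeroes of $\Phi^0$.

For the second statement, we apply \cref{prop:SoV}(ii) with $M=e^{2\alpha r}$. For small $\alpha$, it gives $\Delta(\theta)\leqslant e^{-c_2r}$. We now iterate as in \cite{Nadler}, starting from $\theta^{(0)}=\Re\theta$. Given a real point $\theta^{(n)}$, we choose a nearby real point $\theta^{(n+1)}$ such that $v(\theta^{(n+1)})$ is the joint eigenvalue of $\tilde\bS(\theta^{(n)})$ closest to $v(\theta^{(n)})$. Then $|\theta^{(n+1)}-\theta^{(n)}|\lesssim\Delta(\theta^{(n)})/r$, and $\Delta(\theta^{(n+1)})\leqslant\Delta(\theta^{(n)})/2$ by \eqref{eqn:Lipschitz}. The sequence converges to a point with $\Delta=0$ at a distance $O(e^{-c_2r}/r)$ from $\theta$. Its components are distinct, so it is a solution.
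\end{proof}

\begin{lemma}
\label{lem:Multiplicity}
Let $r\geqslant r_0$, and let $\theta^*\in\cD$ be a solution of multiplicity $D$ for $\nu=\nu_0$. There is a neighbourhood of $\theta^*$ in which $\Phi^0$ has exactly $D$ zeroes, counted with multiplicity, for all $\nu\notin\mathcal R$ close to $\nu_0$. They lie within $C'|\nu-\nu_0|$ of $\theta^*$, where $C'$ may depend on $\ell$ but not on $L$. In particular, if $\nu_0\notin\mathcal R$, then $\theta^*$ is a zero of $\Phi^0$ of multiplicity $D$.
\end{lemma}
\begin{proof}
Let $v^*=v(\theta^*)$. For $0\leqslant\lambda\leqslant1$, we consider the $2N$ equations
\[
\tilde Q(v)=0,\qquad v(\theta)-v^*=\lambda(v-v^*)
\]
for $(\theta,v)$ in a small polydisc around $(\theta^*,v^*)$. Here, $\tilde Q$ is taken at $(\theta,\nu)$. If they hold, then $v$ is a joint eigenvalue of $\tilde\bS(\theta)$. By the argument for \eqref{eqn:Lipschitz}, it is within $C|\theta-\theta^*|+C'|\nu-\nu_0|$ of a joint eigenvalue at $(\theta^*,\nu_0)$. For a suitable polydisc, independent of $\nu$, this eigenvalue can only be $v^*$. Thus
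\[
r|\theta-\theta^*|\lesssim|v-v^*|\leqslant C|\theta-\theta^*|+C'|\nu-\nu_0| .
\]
For large $r$, both $|\theta-\theta^*|$ and $|v-v^*|$ are therefore $O(|\nu-\nu_0|)$. Hence, no zero reaches the boundary, and the number of zeroes does not depend on $\lambda$. For $\lambda=1$, it is the number of zeroes of $\Phi^0$, by \eqref{eqn:PhiQ}. For $\lambda=0$, we have $\theta=\theta^*$. By \cref{prop:SoV}(i), we then count the joint eigenvalues of $\tilde\bS(\theta^*)$ near $v^*$, of which there are $D$.
\end{proof}

Since the zeroes of $\Phi^0$ and their multiplicities do not depend on the choice of representatives, the lemma shows that the same is true of the solutions and of $D$.

\section{The spectrum}
\label{sec:Proofs}

We now combine the results of the last three sections. We fix $\alpha$ so small that \cref{lem:Contraction,lem:Stability} hold.

\subsection{The finite chain}

\begin{proposition}
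\label{prop:Matching}
If $r\geqslant r_0$ and \eqref{eqn:Alpha} holds, then $|E_k-E_k^\BY|\leqslant me^{-cr}$ whenever $\min(E_k,E_k^\BY)\leqslant Em$.
\end{proposition}
\begin{proof}
For each $N$, we consider the union of the open balls of radius $e^{-c_2r}$ around the solutions with energy at most $(E+5)m$. Let $U$ be a connected component that contains a solution with energy at most $(E+3)m$. By \cref{lem:Sparse}, $U$ consists of at most $2^N$ balls, and its closure lies in $\cD$.

\Cref{lem:Stability} implies that $|\Phi^0|>e^{-c_1r}$ on $\partial U$. By \eqref{eqn:PhiClose}, the maps $\Phi$ and $\Phi^0$ have the same number of zeroes in $U$. By \cref{lem:Multiplicity}, this number is the sum of the multiplicities of the solutions in $U$. \Cref{prop:Counting} shows that twice this sum is the number of eigenstates whose zeroes form a point of $U$. We pair these eigenstates with the corresponding entries of the Bethe--Yang list. By \eqref{eqn:Energy}, the paired energies differ by at most $me^{-cr}$.

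It remains to be shown that no eigenstate is missed. Let $E_t\leqslant(E+2)m$. By \cref{prop:Zeroes}, the zeroes of $t$ form a point $\theta\in\cD$, and $\Phi(\theta)=0$ by \cref{prop:Necessary}. By \eqref{eqn:PhiClose} and \cref{lem:Stability}, $\theta$ lies in one of the sets $U$. Hence, the pairing covers all entries of both lists up to $(E+2)m$. This implies the statement for the ordered lists.
\end{proof}

The proof matches the rapidities, and not only the energies. By \eqref{eqn:Factorisation}, it therefore also determines the low-lying eigenvalues of the eight-vertex transfer matrix.

\begin{proof}[Proof of \cref{thm:Main1}]
We take $\ell_0=\ell$ and an interval $I$ around $\nu$, and replace $E$ by $E/m+1$. If $\nu\notin\mathcal R$, then the theorem follows from \cref{prop:Matching}.

If $\nu\in\mathcal R$, then we apply the proposition to $\nu'=\nu+e^{-\alpha r}$. The Hamiltonians for $\nu$ and $\nu'$ differ by $O(Le^{-\alpha r})$ in norm, and so do their ordered eigenvalues. The functions $\varepsilon$ and $p$ do not depend on $\nu$. By \cref{lem:Sparse}, a limit of low-lying solutions is a solution. By \cref{lem:Multiplicity}, the solutions, counted with multiplicity, thus move continuously and with bounded speed as the parameter runs from $\nu$ to $\nu'$. Hence, the Bethe--Yang levels change by $O(e^{-\alpha r})$.
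\end{proof}

\subsection{The scaling limit}

\begin{proof}[Proof of \cref{thm:Main2}]
Since $\nu\notin\mathcal R$, the condition \eqref{eqn:Alpha} holds for large $r$. Thus, (i) follows from \cref{prop:Matching}.

To prove (ii), we let $\ell\to\infty$ at fixed $r$. Locally uniformly, $s_0,s_1,s_2,s_3$ tend to $\nu\sinh(x/\nu)$, $1$, $1$, $\cosh(x/\nu)$, and
\[
b(x)\to\tanh(x/2),\qquad \fb(x)\to e^{-r\cosh x},\qquad Lp(x)\to r\sinh x .
\]
The functions $\tilde\kappa$, $\tilde R$, $w$, $\mathcal C$ and $\tilde t_\theta$ converge, too. We define the equation \eqref{eqn:NLIE} for $\ell=\infty$ with these limits, with integrals over entire lines, and without a periodicity condition on $g$. All our bounds are uniform in $\ell$, so \cref{lem:Contraction} holds for this equation. It defines maps $\Phi^\infty$ and $\Phi^{0,\infty}$. The identities \eqref{eqn:Interpolation} and \eqref{eqn:CharPoly} for $N$ sites pass to the limit. Hence, so do \cref{prop:SoV}(ii) and, by continuity, the equality of multiplicities in (i). Therefore, \cref{sec:BY} applies for $\ell=\infty$, with $\nu$ fixed.

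For $|\Re z|\leqslant\ell/2$, the functions $j_\pm(z)$ are bounded by a multiple of $1/\cosh\Re z$ that does not depend on $\ell$. By Montel's theorem, dominated convergence and the uniqueness in \cref{lem:Contraction}, $g_\theta$ converges to the solution $g^\infty_\theta$ of the limiting equation. Hence, $\Phi\to\Phi^\infty$ locally uniformly on the limiting set $\cD$. The bound \eqref{eqn:EnergyError} justifies the limit in \eqref{eqn:Energy}. It shows that $E_t/m$, as a function of $\theta$, converges locally uniformly to
\begin{equation}
\label{eqn:LimitEnergy}
\mathcal E(\theta)=\sum_{j=1}^N\cosh\theta_j-\frac1{2\pi}\int_{\mathbb R}\cosh s\,\ln\big(1+e^{-r\cosh s}g^\infty_\theta(s)\big)\,\diff s .
\end{equation}

Let $U$ be one of the components in the proof of \cref{prop:Matching}, constructed for $\ell=\infty$. As in that proof, $\Phi^\infty$ has no zeroes on $\partial U$, and its number of zeroes in $U$ is the total multiplicity of the limiting Bethe--Yang solutions in $U$. By uniform convergence, the zeroes of $\Phi$ in $U$ converge to those of $\Phi^\infty$, with multiplicities. \Cref{prop:Counting} identifies them with pairs of eigenstates.

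Conversely, by \cref{prop:Zeroes}, the zeroes of the eigenvalues with $E_t\leqslant(E+2)m$ stay in a compact subset of $\cD$. They can accumulate only at zeroes of $\Phi^\infty$, and these lie in the sets $U$. Thus, the rescaled low-lying spectrum converges to the list of the values \eqref{eqn:LimitEnergy} at the zeroes of $\Phi^\infty$, each repeated twice its multiplicity. These values are within $e^{-cr}$ of the levels $\mathcal E^\SG_k(r)$.
\end{proof}

\section{Conclusion}
\label{sec:Conclusion}

We have shown that the Bethe--Yang equations for the kinks give the complete low-lying spectrum of the antiferromagnetic XYZ chain, with the correct multiplicities. Two facts account for this result. The first is that the fused transfer matrix is the partial trace of an isometry, which controls all eigenvalues at once. The second is that the fused eigenvalue solves, up to exponentially small terms, the quadratic equations of a second eight-vertex model. This model has one site per kink and the parameter $\nu-1$.

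Several cases remain open. For the periodic chain of even length, \cref{prop:Zeroes} still holds, but \eqref{eqn:NonResn} fails for every $\nu$, and our method does not give the multiplicities. For $J_3<0$, the scalar product used in \cref{prop:Fusion} is indefinite, and bound states are expected. We have not treated the open chains of \cite{HL2}, where boundary bound states and reflection matrices should appear. Moreover, our results concern the spectrum in finite volume. We neither construct wave operators, nor compare the limit with an independently defined continuum Hamiltonian.

Finally, \cref{thm:Main2} requires $r=mL$ to be large, depending on the energy, whereas the bound \eqref{eqn:gBound} holds for all $r$. We expect that this restriction can be removed.

\begin{conjecture}
For all $\nu>2$, $r>0$ and $k\geqslant1$, every $\beta$ and each parity of $L$, the ratio $E_k/m$ converges as $L,\ell\to\infty$ with $mL=r$.
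\end{conjecture}

\begin{thebibliography}{99}

\bibitem{HL1}
C.~Hagendorf and J.~Li\'enardy, \emph{On the transfer matrix of the supersymmetric eight-vertex model. I. Periodic boundary conditions}, J. Stat. Mech. (2018) 033106.

\bibitem{HL2}
C.~Hagendorf and J.~Li\'enardy, \emph{On the transfer matrix of the supersymmetric eight-vertex model. II. Open boundary conditions}, arXiv:1911.03348 (2019).

\bibitem{JKM}
J.D.~Johnson, S.~Krinsky and B.M.~McCoy, \emph{Vertical-arrow correlation length in the eight-vertex model and the low-lying excitations of the X-Y-Z Hamiltonian}, Phys. Rev. A \textbf{8} (1973) 2526.

\bibitem{Luther}
A.~Luther, \emph{Eigenvalue spectrum of interacting massive fermions in one dimension}, Phys. Rev. B \textbf{14} (1976) 2153.

\bibitem{FT}
L.D.~Faddeev and L.A.~Takhtajan, \emph{What is the spin of a spin wave?}, Phys. Lett. A \textbf{85} (1981) 375.

\bibitem{ZZ}
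A.B.~Zamolodchikov and Al.B.~Zamolodchikov, \emph{Factorized $S$-matrices in two dimensions as the exact solutions of certain relativistic quantum field theory models}, Ann. Phys. \textbf{120} (1979) 253.

\bibitem{WW}
E.T.~Whittaker and G.N.~Watson, \emph{A course of modern analysis}, Cambridge University Press (1927).

\bibitem{Baxter}
R.J.~Baxter, \emph{One-dimensional anisotropic Heisenberg chain}, Ann. Phys. \textbf{70} (1972) 323.

\bibitem{BdVV}
O.~Babelon, H.J.~de Vega and C.M.~Viallet, \emph{Analysis of the Bethe ansatz equations of the XXZ model}, Nucl. Phys. \textbf{B220} (1983) 13.

\bibitem{FIJKMY}
O.~Foda, K.~Iohara, M.~Jimbo, R.~Kedem, T.~Miwa and H.~Yan, \emph{An elliptic quantum algebra for $\widehat{sl}_2$}, Lett. Math. Phys. \textbf{32} (1994) 259.

\bibitem{Takebe}
T.~Takebe, \emph{Bethe ansatz for higher spin eight-vertex models}, J. Phys. A: Math. Gen. \textbf{28} (1995) 6675.

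\bibitem{FR}
D.~Fioravanti and M.~Rossi, \emph{From finite geometry exact quantities to (elliptic) scattering amplitudes for spin chains: the 1/2-XYZ}, JHEP \textbf{08} (2005) 010.

\bibitem{Stroganov}
Y.G.~Stroganov, \emph{A new calculation method for partition functions in some lattice models}, Phys. Lett. A \textbf{74} (1979) 116.

\bibitem{KZ}
A.~Kl\"umper and J.~Zittartz, \emph{Eigenvalues of the eight-vertex model transfer matrix and the spectrum of the XYZ Hamiltonian}, Z. Phys. B \textbf{71} (1988) 495.

\bibitem{DdV}
C.~Destri and H.J.~de Vega, \emph{New thermodynamic Bethe ansatz equations without strings}, Phys. Rev. Lett. \textbf{69} (1992) 2313.

\bibitem{Kozlowski}
K.K.~Kozlowski, \emph{On condensation properties of Bethe roots associated with the XXZ chain}, Comm. Math. Phys. \textbf{357} (2018) 1009.

\bibitem{DKLM}
H.~Duminil-Copin, K.K.~Kozlowski, P.~Lammers and I.~Manolescu, \emph{Gaussian free field convergence of the six-vertex model with $-1\leq\Delta\leq-\frac12$}, arXiv:2603.06268 (2026).

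\bibitem{Cao}
J.~Cao, S.~Cui, W.-L.~Yang, K.~Shi and Y.~Wang, \emph{Spin-1/2 XYZ model revisit: general solutions via off-diagonal Bethe ansatz}, Nucl. Phys. \textbf{B886} (2014) 185.

\bibitem{NT}
G.~Niccoli and V.~Terras, \emph{The eight-vertex model with quasi-periodic boundary conditions}, J. Phys. A: Math. Theor. \textbf{49} (2016) 044001.

\bibitem{QSystem}
\emph{Complete spectrum of the XYZ spin chain from a $Q$-system}, arXiv:2612.10846 (2026).

\bibitem{KRS}
P.P.~Kulish, N.Yu.~Reshetikhin and E.K.~Sklyanin, \emph{Yang--Baxter equation and representation theory: I}, Lett. Math. Phys. \textbf{5} (1981) 393.

\bibitem{MN}
J.M.~Maillet and G.~Niccoli, \emph{On quantum separation of variables}, J. Math. Phys. \textbf{59} (2018) 091417.

\bibitem{GKV}
N.~Gromov, V.~Kazakov and P.~Vieira, \emph{Finite volume spectrum of 2D field theories from Hirota dynamics}, JHEP \textbf{12} (2009) 060.

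\bibitem{GH}
P.~Griffiths and J.~Harris, \emph{Principles of algebraic geometry}, Wiley (1978).

\bibitem{Sklyanin}
E.K.~Sklyanin, \emph{Some algebraic structures connected with the Yang--Baxter equation}, Funct. Anal. Appl. \textbf{16} (1982) 263.

\bibitem{Nadler}
S.B.~Nadler, \emph{Multi-valued contraction mappings}, Pacific J. Math. \textbf{30} (1969) 475.

\end{thebibliography}
\end{document}
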